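# Pointwise inference for optimal transport maps that may be discontinuous

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the value at a point of the optimal transport map between two Hölder densities, from one sample of each. The densities live on bounded Lipschitz domains with a smooth twisted cost, or on a closed Riemannian manifold, in dimension $d\ge3$. No convexity or curvature condition is imposed, so the map may be discontinuous. We prove that a high-order kernel plug-in estimator is asymptotically normal at every point of an open set of full measure. This yields confidence regions. The estimator also attains the locally optimal rate at these points. The main step shows that sampling noise near the singular set does not affect the map elsewhere, to first order.

## 1. Introduction

We consider two probability densities $f$ and $g$, a cost $c$, and the map $T$ minimizing
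$$\int c(x,T(x))f(x)\,dx$$
among the maps that send $f$ to $g$. Our aim is a confidence region for $T(x_0)$, built from a sample of each density. Such regions are needed for multivariate quantiles and for the analysis of unpaired samples; see the survey [2]. Earlier work falls into two families.

The first family assumes that $T$ is globally regular. Minimax rates were found in [13] and attained by plug-in estimators in [18]. A pointwise central limit theorem on the flat torus was proved in [17]. Related stability bounds for general costs appear in [10]. However, smooth densities do not give a smooth map. It can jump when the target is not convex [4]. It can also jump when the Ma–Trudinger–Wang (MTW) condition fails, as it does on every manifold with some negative sectional curvature [16].

The second family avoids regularity. It provides Hölder stability estimates [9, 14] and integrated error bounds [6], but no pointwise limit law. Inference for non-smooth maps is listed as unresolved in [2, Section 4.6], apart from special cases.

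We solve this problem for pointwise inference between positive Hölder densities in dimension $d\ge3$. By partial regularity [8], $T$ is smooth on an open set $R$ of full measure. We prove a central limit theorem at every point of $R$, for a plug-in estimator with a single bandwidth. Neither the estimator nor the confidence region requires knowledge of $R$.

The difficulty is that optimal transport is not local. A jump surface carries a fixed share of the Hessian of the potential. Noise near that surface could therefore move the map at $x_0$ by as much as its standard deviation, and global estimates alone do not exclude this. We exclude it in two steps. First, the singular part of the Hessian has a null direction, and almost all of the noise can be transported along that direction at negligible cost. Second, a localized duality identity turns this fact into a bound on the long-range error.

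Section 2 gives the setting and Section 3 the estimator. The main results are in Section 4 and are compared with earlier ones in Section 5. All proofs are in Appendix A.

## 2. Setting

### 2.1 Model and purpose

We observe independent samples $X_1,\dots,X_n$ with density $f$ on $\mathcal X$, and $Y_1,\dots,Y_n$ with density $g$ on $\mathcal Y$. The spaces and the cost are known.

Under the assumptions below, $T$ exists and is unique [21]. There are Lipschitz potentials, unique up to a constant, with
$$\phi(x)=\min_{y\in\mathcal Y}\{c(x,y)-\psi(y)\},\qquad \psi(y)=\min_{x\in\mathcal X}\{c(x,y)-\phi(x)\}.$$
The gap $D(x,y)=c(x,y)-\phi(x)-\psi(y)$ is nonnegative and vanishes on the graph of $T$.

### 2.2 Notation and assumptions

**(A1)** We have $d\ge3$, and one of the following holds.

1. $\mathcal X$ and $\mathcal Y$ are closures of bounded connected Lipschitz domains of $\mathbb R^d$. The cost is smooth near $\mathcal X\times\mathcal Y$. On $\mathcal X\times\mathcal Y$, the maps $y\mapsto\nabla_xc$ and $x\mapsto\nabla_yc$ are injective and $\det\nabla_{xy}c\neq0$.
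2. $\mathcal X=\mathcal Y$ is a smooth compact connected Riemannian $d$-manifold without boundary, and $c=\operatorname{dist}^2/2$.

**(A2)** The densities are bounded away from zero and belong to $C^s$ for some non-integer $s>0$.

**(A3)** The bandwidth satisfies $n^{-b}\le h\le Cn^{-1/(2s+d)}$ for some $b<1/d$.

Set
$$\delta=(nh^{d-2})^{-1/2}.$$
Then $n^{-1/2}=o(\delta)$ and $h^{s+1}=O(\delta)$. Moreover, $h^{s+1}=o(\delta)$ when $nh^{2s+d}\to0$.

We write $\Omega$ for the interior of $\mathcal X$, and $\langle\cdot,\cdot\rangle$ for the integral of a product. "W.h.p." means with probability tending to one. The constants $C$ may change between lines, and the small exponents $\alpha,\gamma>0$ may decrease.

The *regular set* $R$ consists of the points $x\in\Omega$ with two properties. Near $x$, the map $T$ is a $C^{s+1}$ diffeomorphism onto an open subset of the interior of $\mathcal Y$. Near $(x,T(x))$, the cost is smooth.

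Besides standard linear elliptic estimates, we use three published results.

**(F1)** The set $R$ is open and has full measure [8, Theorems 1.3–1.4 and their proofs].

**(F2)** For $\alpha\in(0,1)$ there are $\eta_0,C_0>0$ with the following property. Let $\mathcal C_1,\mathcal C_2$ be closed sets with $B_{1/3}\subset\mathcal C_i\subset B_3$. Let $\tilde\phi$ be a potential for a cost $\tilde c$, whose map sends $\tilde f$ on $\mathcal C_1$ to $\tilde g$ on $\mathcal C_2$. Assume that all zero-gap partners of points of $\mathcal C_1$ lie in $B_3$, and that
$$\|\tilde f-1\|_{C^\alpha(\mathcal C_1)}+\|\tilde g-1\|_{C^\alpha(\mathcal C_2)}+\|\tilde c+x\cdot y\|_{C^3(B_3\times B_3)}+\big\|\tilde\phi+\tfrac12|x|^2\big\|_{L^\infty(B_3)}\le\eta_0 .$$
Then $\|\tilde\phi\|_{C^{2,\alpha}(B_{1/9})}\le C_0$. This is [8, Theorems 4.3 and 5.3], with the bound given by their proof. An explicit estimate is written out in [20, Theorem 1.1].

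**(F3)** The singular part of the derivative of a BV vector field has a rank-one polar density almost everywhere with respect to its total variation [1].

The potentials are $C^2$ on $R$ and $T(R)$. Hence each point of these sets has exactly one zero-gap partner. On $R$, put
$$M=\nabla_{xy}c(x,T(x)),\qquad J=\nabla T,\qquad A=(\nabla_{xx}c-\nabla^2\phi)^{-1}=-(MJ)^{-1},\qquad a=fA .$$
The matrix $A$ is symmetric and positive definite.

## 3. Estimation procedure and preliminary results

### 3.1 A boundary-corrected kernel estimator

High-order kernels require a correction at the boundary. On cubes, mirror transformations do this by turning the window inward [3, 7]. On general domains we average local polynomial projections.

Let $\omega$ be a smooth radial probability density, positive exactly on the open unit ball. For $z\in\mathcal X$, define
$$\omega_z(x)=\frac{\omega(\operatorname{dist}(x,z)/h)}{\int_{\mathcal X}\omega(\operatorname{dist}(x,z')/h)\,dz'} .$$
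Let $P_z$ be the orthogonal projection in $L^2(\mathcal X,\omega_z)$ onto polynomials of degree at most $\lceil s\rceil$, in normal coordinates at $z$. Let $K_h(x,x')$ be the kernel of the operator
$$K_h\varphi=\int_{\mathcal X}\omega_z\,P_z\varphi\,dz,$$
and set $\hat f=n^{-1}\sum_iK_h(\cdot,X_i)$. Define $\hat g$ in the same way.

In normal coordinates at an interior point, $h^dK_h(hx,hx')$ converges locally uniformly to
$$K(x-x')=\int\omega(x-z)\,\Pi(x-z,x'-z)\,\omega(x'-z)\,dz .$$
Here $\Pi$ is the polynomial reproducing kernel in $L^2(\omega)$.

**Lemma 3.1.** Assume (A1)–(A3), and let $\rho=\hat f-K_hf$.

(i) The kernel $K_h$ is symmetric, integrates to one, and vanishes at distance greater than $2h$. It is bounded by $Ch^{-d}$ and has Lipschitz constant at most $Ch^{-d-1}$.

(ii) With the infimum taken over polynomials of degree at most one,
$$|\langle\varphi,K_hf-f\rangle|\le Ch^{s-d}\int_{\mathcal X}\inf_p\int_{B(z,h)\cap\mathcal X}|\varphi-p|\;dz\le Ch^{s+1}\|\nabla\varphi\|_1 .$$

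(iii) For $p\ge2$,
$$\|\langle\varphi,\rho\rangle\|_{L^p(\mathbb P)}\le C_p\big(n^{-1/2}\|K_h\varphi\|_2+n^{1/p-1}\|K_h\varphi\|_p\big).$$
The right side is $O(\delta)$ if $|\varphi|\le C\operatorname{dist}(x,\cdot)^{1-d}$ for some $x$.

(iv) W.h.p., $\|\rho\|_\infty+\|\hat f-f\|_{C^\alpha}\le n^{-\gamma}$.

Thus $\hat f$ and $\hat g$ are w.h.p. probability densities bounded away from zero. On this event, let $\hat T$ be the optimal map between them, with potentials $\hat\phi,\hat\psi$ and gap $\hat D$. Elsewhere define $\hat T$ arbitrarily.

### 3.2 The effect of the singular set

Write $u=\hat\phi-\phi$ and $v=\hat\psi-\psi$, normalized by $\langle u,f\rangle=0$. Let $\pi$ and $\hat\pi$ be the two optimal plans. Since $D-\hat D=u(x)+v(y)$, we have the usual duality identity (compare [18]):
$$\mathcal E:=\int D\,d\hat\pi+\int\hat D\,d\pi=\langle u,\hat f-f\rangle+\langle v,\hat g-g\rangle .\tag{1}$$
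We assume (A1)–(A3) throughout this subsection.

**Lemma 3.2.** We have $\mathcal E=O_P(\delta^2)$ and $\|u\|_{W^{1,1}}+\|v\|_{W^{1,1}}=O_P(\delta)$. Also $\|u\|_{H^1(U)}=O_P(\delta)$ for every open $U\Subset R$.

The next proposition is the key step. It says that the singular set and the boundary contribute nothing to (1) at leading order.

**Proposition 3.3.** For every $\eta>0$ there is a compact set $F\subset R$ such that every Borel function $\zeta:\mathcal X\to[0,1]$ vanishing on $F$ satisfies
$$\limsup_n\mathbb P\big(|\langle\zeta u,\rho\rangle|>\eta\delta^2\big)\le\eta .$$
The same holds on $\mathcal Y$, with $v$, $\hat g-K_hg$ and $T(R)$.

Define a signed density $\varrho$ on $R$ by
$$\langle\chi,\varrho\rangle=\langle\chi\circ T^{-1},\hat g-g\rangle-\langle\chi,\hat f-f\rangle .$$

**Lemma 3.4.** On any coordinate ball compactly contained in $R$, w.h.p., $\|u\|_{C^2}\le n^{-\gamma}$ and
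$$\operatorname{div}(a\nabla u)=\varrho+\operatorname{div}q,\qquad |q|\le n^{-\gamma}|\nabla u| .\tag{2}$$

**Proposition 3.5.** If $nh^{2s+d}\to0$, then $\inf_{t\in\mathbb R}\|u-t\|_{L^1(B)}=o_P(\delta)$ for every coordinate ball $B\Subset R$.

## 4. Central limit theorem

We use normal coordinates at $x_0$ and $T(x_0)$, and write $\widehat K(k)=\int e^{-ik\cdot x}K(x)\,dx$.

**Theorem 4.1 (Central limit theorem).** Assume (A1)–(A3) and $nh^{2s+d}\to0$. For every $x_0\in R$,
$$\sqrt{nh^{d-2}}\,\big(\hat T(x_0)-T(x_0)\big)\xrightarrow{\ \mathcal L\ }\mathcal N(0,\Sigma).$$
With all matrices evaluated at $x_0$, the covariance is the positive definite matrix
$$\Sigma=\frac{1}{(2\pi)^df(x_0)}\,M^{-1}\left[\int_{\mathbb R^d}\frac{kk^\top}{(k^\top Ak)^2}\Big(|\widehat K(k)|^2+|\widehat K(J^{-\top}k)|^2\Big)dk\right]M^{-\top}.\tag{3}$$

Let $\hat\Sigma$ be obtained from (3) by substituting $\hat f(x_0)$, $\nabla_{xy}c(x_0,\hat T(x_0))$ and $\nabla\hat T(x_0)$ for $f(x_0)$, $M$ and $J$, with $A=-(MJ)^{-1}$.

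**Corollary 4.2 (Confidence regions).** Under the same assumptions, the set
$$\big\{\exp_{\hat T(x_0)}z:\ z^\top\hat\Sigma^{-1}z\le\delta^2\chi^2_{d,1-\tau}\big\}$$
contains $T(x_0)$ with probability tending to $1-\tau$. Here $\chi^2_{d,1-\tau}$ is the chi-square quantile, and $\exp_yz=y+z$ on domains.

Call a sequence of pairs of densities $(f_n,g_n)$ *admissible* if it is bounded in $C^s$ and converges uniformly to $(f,g)$. Let $T_n$ be its optimal maps.

**Theorem 4.3 (Optimal rate).** Assume (A1)–(A2), let $x_0\in R$, and put $\varepsilon_n=n^{-(s+1)/(2s+d)}$.

(i) If $h=n^{-1/(2s+d)}$, then $\operatorname{dist}(\hat T(x_0),T_n(x_0))=O_P(\varepsilon_n)$ under every admissible sequence.

(ii) There are an admissible sequence and $c_0>0$ such that, for large $n$, every estimator has error at least $c_0\varepsilon_n$ at $x_0$ with probability at least $1/4$, under either $(f,g)$ or $(f_n,g_n)$.

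**Remark 4.4.** We make no claim at singular points, for $d\le2$, or for unknown supports. The convergence in Theorem 4.1 is not claimed to be uniform as $x_0$ approaches the singular set.

## 5. Comparison with existing methods

**Smooth plug-in estimators.** The closest result is [17], which treats the quadratic cost on the torus, where $T$ is globally smooth. If $f$ is known, our proof applies with $\hat f=f$, and the term $|\widehat K(k)|^2$ disappears from (3). For $M=-I$ this is the covariance of [17]. The use of a linearized equation with frozen coefficients also follows [17]. What is new is that the same law holds without global regularity, for general costs and on manifolds.

**Methods without regularity.** The estimates of [6, 9, 14] allow more general target measures than ours. They lose a power of the density error, so they cannot identify a pointwise limit. Theorem 4.3 shows that no power and no logarithm is lost on $R$.

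**Other limit laws.** The recent results [11, 15] concern potentials or scalar functionals of the map. They do not give a limit law for $T(x_0)$.

## Appendix A. Proof of the results

### A.1 Proof of Lemma 3.1

Each set $B(z,h)\cap\mathcal X$ contains a ball of radius comparable to $h$. The rescaled Gram matrices are therefore uniformly invertible. Together with $\int\omega_z\,dz=1$ and $P_z1=1$, this gives (i).

Taylor's formula gives $|P_zf-f|\le Ch^s$ on $B(z,h)\cap\mathcal X$. Moreover, $P_zf-f$ is orthogonal to polynomials in $L^2(\omega_z)$. This proves the first bound in (ii), which is a product of two approximation errors as for twicing kernels [19]. The second bound follows from the local Poincaré inequality on Lipschitz domains.

Part (iii) is Rosenthal's inequality. For its last assertion, use $|K_h\varphi|\le C(h+\operatorname{dist}(x,\cdot))^{1-d}$. Since $d\ge3$, this gives $\|K_h\varphi\|_p\le Ch^{1-d+d/p}$. The two terms are then at most $C\delta$ and $C\delta(nh^d)^{1/p-1/2}$.

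Finally, Bernstein's inequality on a polynomially fine grid gives $\|\rho\|_\infty=O_P(\sqrt{\log n/(nh^d)})$. The bias is $O(h^s)$, and $\hat f$ has Lipschitz constant $O(n^2)$. Interpolation gives (iv). ∎

### A.2 Proof of Lemma 3.2 and Proposition 3.3

We argue on $\mathcal X$; the arguments on $\mathcal Y$ are symmetric. Split $\mathcal X$ into finitely many small Borel pieces $Q$, each compactly contained in a coordinate ball. In coordinates, measures are represented by their Lebesgue densities. On domains, the defining formula extends $\phi$ to a neighbourhood of $\mathcal X$, and $D\ge0$ persists there.

**Second differences.** Choose $\Lambda$ such that $\Lambda|x|^2-c(x,y)$ is convex in each chart, for every $y$. Then $\Phi=\Lambda|x|^2-\phi$ is convex and Lipschitz.

Let $x$ be a point where $\phi$ and $\hat\phi$ are differentiable, and let $y=\hat T(x)$. The function $c(\cdot,y)-\hat\psi(y)$ touches $\hat\phi$ from above at $x$. Semiconcavity therefore gives
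$$c(x+z,y)\le c(x,y)+\nabla\hat\phi(x)\cdot z+\Lambda|z|^2 .$$
Hence
$$0\le D(x+z,y)\le D(x,y)+\nabla u(x)\cdot z+\big[\Phi(x+z)-\Phi(x)-\nabla\Phi(x)\cdot z\big].$$
By convexity, the bracket is at most $\square_z\Phi(x):=\Phi(x+z)+\Phi(x-z)-2\Phi(x)$. Taking $z=\pm re$ for a unit vector $e$, we obtain
$$r|\partial_eu(x)|\le D(x,\hat T(x))+\square_{re}\Phi(x).\tag{4}$$
If $E_r$ is the closed $r$-neighbourhood of $E$, then
$$\int_E\square_{re}\Phi\le r^2\,\partial_{ee}\Phi(E_r),\tag{5}$$
where $\partial_{ee}\Phi$ is a nonnegative measure. Integrated bounds of this kind for convex potentials are also used in [5].

Since $\hat f$ is bounded below, $\int D(x,\hat T(x))\,dx\le C\mathcal E$. Equations (4)–(5) give $\|\nabla u\|_1\le C(\mathcal E/r+r)$ for all small $r$, and likewise for $v$. Also $\mathcal E\le C$ and $|\langle v,g\rangle|\le\mathcal E$. Optimizing in $r$ and using Poincaré's inequality yields
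$$\|u\|_{W^{1,1}}+\|v\|_{W^{1,1}}\le C\sqrt{\mathcal E}.\tag{6}$$
On compact subsets of $R$ we have $\square_{re}\Phi\le Cr^2$, so (4) gives
$$|\nabla u|^2\le C\,D(x,\hat T(x)).\tag{7}$$

**Lemma A.1.** Let $E$ be a Borel set at positive distance from the complement of an open set $U$ in a chart. Let $\xi$ be a random function vanishing outside $E\cap\Omega$, such that
$$\sup_x\|\xi(x)\|_{L^4(\mathbb P)}\le\kappa\delta,\qquad |\xi(x)|\le o_P(1)\min\{1,\operatorname{dist}(x,\partial\mathcal X)\}$$
uniformly in $x$. For each fixed $\theta>0$, w.h.p.,
$$\int|\xi\,\partial_eu|\le\theta\int_{E\cap\Omega}D(x,\hat T(x))\,dx+W,$$
where $W\ge0$ and $\mathbb EW\le C\theta^{-1}\kappa^2\delta^2\,\partial_{ee}\Phi(U\cap\Omega)$.

*Proof.* Put $r_j=2^j\kappa\delta/\theta$ for $j\in\mathbb Z$. Let $E^j$ be the set of $x\in E\cap\Omega$ whose distance to the complement of $U\cap\Omega$ is at least $2r_j$.

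At each $x$ with $\xi(x)\neq0$, apply (4) with the index $j$ for which $r_j/2<|\xi(x)|/\theta\le r_j$. W.h.p. every such $x$ belongs to the corresponding $E^j$. The inequality thus holds with
$$W=\theta\sum_j\int_{E^j}\mathbf 1\{|\xi|>2^{j-1}\kappa\delta\}\,\square_{r_je}\Phi .$$
Now use (5), Markov's inequality, and $\sum_j4^j\min(1,2^{4-4j})<\infty$. ∎

**An inward representation.** For each piece $Q$, choose a smooth probability density $\beta$ supported in the unit ball and in an inward cone. By this we mean that $z+y\in\mathcal X$ and $\operatorname{dist}(z+y,\partial\mathcal X)\ge|y|/C$, whenever $z\in Q$ and $y$ is a short vector of the cone. For small $\ell$, put
$$\beta_\ell=\ell^{-d}\beta(\cdot/\ell),\qquad \Gamma_\ell(y)=y\int_0^1t^{-d-1}\beta_\ell(y/t)\,dt .$$
Then $|\Gamma_\ell(y)|\le C|y|^{1-d}\mathbf 1\{|y|\le\ell\}$, with $C$ independent of $\ell$. Integrating $\nabla u$ along segments gives Sobolev's representation
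$$\langle u,\tilde\rho\rangle=\int u\,(\beta_\ell*\tilde\rho)-\int\nabla u\cdot(\Gamma_\ell*\tilde\rho).\tag{8}$$

Take $\tilde\rho=\zeta\rho$, where $\zeta$ is deterministic, $0\le\zeta\le1$, and $\zeta$ vanishes outside $Q$. Every derivative of $\beta_\ell*\tilde\rho$ has pointwise variance $O(1/n)$. Sobolev embedding gives
$$\|\beta_\ell*\tilde\rho\|_\infty=O_P(n^{-1/2}).\tag{9}$$
Because the cone points inward, $|\Gamma_\ell*\tilde\rho(x)|\le C\|\rho\|_\infty\min\{1,\operatorname{dist}(x,\partial\mathcal X)\}$. By Lemma 3.1, each coordinate of $\Gamma_\ell*\tilde\rho$ satisfies the hypotheses of Lemma A.1 with $\kappa=C$.

**Proof of Lemma 3.2.** Apply (8) with $\zeta=\mathbf 1_Q$, and sum over the pieces of both spaces. Bound the bias by Lemma 3.1(ii). Equations (1), (6) and (9) give, w.h.p.,
$$\mathcal E\le C\theta\mathcal E+\theta^{-1}O_P(\delta^2)+O_P(n^{-1/2}+h^{s+1})\sqrt{\mathcal E}.$$
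Fixing $\theta$ small gives $\mathcal E=O_P(\delta^2)$. The other assertions follow from (6), (7) and Poincaré's inequality on small balls. ∎

**Proof of Proposition 3.3.** It suffices to treat one piece $Q$. Let $U$ be an open neighbourhood of $\overline Q$, relatively compact in its chart. Let $\sigma$ be the finite measure $\Delta\Phi$ on $U\cap\Omega$. Fix $\epsilon,\theta\in(0,1)$ and $L\ge1$.

*Step 1: choice of directions.* The set $N=(U\cap\Omega)\setminus R$ is Lebesgue null. By (F3), on $N$ we have $\nabla^2\Phi=e(x)\otimes e(x)\,\sigma$ for a unit vector field $e$.

Split $N$ into finitely many Borel sets, on each of which a fixed unit vector $e_i$ satisfies $(e_i\cdot e(x))^2\le\epsilon$. By inner regularity, there are compact subsets $F_1,\dots,F_m$ of these sets, and a compact set $F_0\subset R\cap U$, such that
$$\sigma\big((U\cap\Omega)\setminus(F_0\cup\dots\cup F_m)\big)\le\epsilon .$$
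By outer regularity, there are pairwise disjoint open sets $U_i\Subset U\cap\Omega$ containing $F_i$, for $i\ge1$, with
$$\sum_{i\ge1}\partial_{e_ie_i}\Phi(U_i)\le C\epsilon .\tag{10}$$
Choose $\ell$ so small that the closed $6\ell$-neighbourhoods of $F_i$, $F_0$ and $Q$ lie in $U_i$, $R$ and $U$, respectively. Let $F$ be the closed $3\ell$-neighbourhood of $F_0$.

Suppose that $\zeta$ vanishes on $F$. Write $\zeta\mathbf 1_Q=\zeta_*+\sum_{i\ge1}\zeta_i$, where $\zeta_i$ is the part within distance $3\ell$ of $F_i$.

*Step 2: the term $\zeta_*$.* The field $\Gamma_\ell*(\zeta_*\rho)$ is supported at distance at least $2\ell$ from all of $F_0,\dots,F_m$. Apply (8), (9) and Lemma A.1, with the open set $U\setminus(F_0\cup\dots\cup F_m)$. This gives
$$|\langle\zeta_*u,\rho\rangle|\le C\theta\mathcal E+W_*+o_P(\delta^2),\qquad \mathbb EW_*\le C\theta^{-1}\epsilon\delta^2 .$$

*Step 3: the terms $\zeta_i$.* We first average along a segment of length $Lh$ in the direction $e_i$. Set
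$$\tilde\rho_i(x)=\int_0^1(\zeta_i\rho)(x-tLhe_i)\,dt,\qquad \xi_i(x)=Lh\int_0^1(1-t)(\zeta_i\rho)(x-tLhe_i)\,dt .$$
Integration by parts in $t$ gives
$$\langle\zeta_iu,\rho\rangle=\langle u,\tilde\rho_i\rangle-\int\xi_i\,\partial_{e_i}u .$$
Rosenthal's inequality gives $\|\rho(x)\|_{L^4(\mathbb P)}\le C(nh^d)^{-1/2}$. Thus Lemma A.1 applies to $\xi_i$, in the direction $e_i$, with $\kappa=CL$ and the open set $U_i$.

Apply (8) to $\tilde\rho_i$. This is legitimate because its support stays inside $U_i$, and (9) still holds. We have $\Gamma_\ell*\tilde\rho_i(x)=\langle\varphi,\rho\rangle$ for a function $\varphi$ satisfying
$$|K_h\varphi(z)|\le C\int_0^1\big(h+|x-z-tLhe_i|\big)^{1-d}dt .$$
Consequently $\|K_h\varphi\|_2\le C\tau_Lh^{1-d/2}$, where
$$\tau_L=\Big\|\int_0^1(1+|\cdot-tLe_i|)^{1-d}\,dt\Big\|_{L^2(\mathbb R^d)} .$$
This quantity does not depend on $e_i$. Since $(1+|\cdot|)^{1-d}\in L^2$, Plancherel's theorem and dominated convergence give $\tau_L\to0$ as $L\to\infty$. The second term in Lemma 3.1(iii), with $p=4$, is $o(\delta)$. For large $n$, Lemma A.1 therefore applies to the coordinates of $\Gamma_\ell*\tilde\rho_i$, with $\kappa=C\tau_L$ and the open set $U_i$.

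*Step 4: conclusion.* Sum over $i$, using (10) and the disjointness of the $U_i$. W.h.p.,
$$|\langle\zeta\mathbf 1_Qu,\rho\rangle|\le C\theta\mathcal E+W+o_P(\delta^2),\qquad \mathbb EW\le C\theta^{-1}(L^2\epsilon+\tau_L^2)\delta^2 .$$
The constant $C$ does not depend on $\theta$, $L$, $\epsilon$ or $m$. By Lemma 3.2 and Markov's inequality, it remains to choose $\theta$ small, then $L$ large, and then $\epsilon$ small. ∎

### A.3 Proof of Lemma 3.4 and Proposition 3.5

**Proof of Lemma 3.4.** The potentials are uniformly Lipschitz. Lemma 3.2 and interpolation give $\|u\|_\infty+\|v\|_\infty\le n^{-\gamma}$ w.h.p. By compactness,
$$\{\hat D=0\}\text{ lies in an }o_P(1)\text{-neighbourhood of }\{D=0\}.\tag{11}$$

Fix $x_1\in R$. Normalize the problem at $(x_1,T(x_1))$ as in [8, Section 3]. That is, subtract functions of one variable from the cost, change coordinates linearly so that $A=I$ and $M=-I$, dilate, and divide the densities by their common value. For a fixed large dilation, $(f,g,c,\phi)$ satisfies the smallness condition of (F2) with $\eta_0/2$. By Lemma 3.1(iv), the estimated problem satisfies it with $\eta_0$ w.h.p.

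Take $\mathcal C_1=\overline B_1$, and let $\mathcal C_2$ be its set of zero-gap partners for $\hat D$. By (11), $B_{1/3}\subset\mathcal C_2\subset B_3$. Almost every $y$ has a unique partner, so $\hat T$ sends $\hat f\mathbf 1_{\mathcal C_1}$ to $\hat g\mathbf 1_{\mathcal C_2}$. Now (F2) bounds $\hat\phi$ in $C^{2,\alpha}$ near $x_1$. A finite covering and interpolation give $\|u\|_{C^2}\le n^{-\gamma}$.

Put $S=T^{-1}\circ\hat T$. Since $\nabla u=\nabla_xc(x,\hat T)-\nabla_xc(x,T)$, we have
$$\|S-\mathrm{id}\|_{C^1}\le n^{-\gamma},\qquad S-\mathrm{id}=-A\nabla u+O(n^{-\gamma}|\nabla u|).\tag{12}$$
Let $S_t=\mathrm{id}+t(S-\mathrm{id})$. For a test function $\chi$, the transport conditions and (11) give
$$\langle\chi,\varrho\rangle=\int(\chi\circ S-\chi)\hat f=\int\nabla\chi\cdot V,\qquad V=\int_0^1\frac{(S-\mathrm{id})\hat f}{\det\nabla S_t}\circ S_t^{-1}\,dt .$$
By (12), the value of $S-\mathrm{id}$ at $S_t^{-1}(x)$ differs from its value at $x$ by $O(n^{-\gamma}|S(x)-x|)$. Thus $V=-a\nabla u+q$ with $|q|\le n^{-\gamma}|\nabla u|$. This is (2). ∎

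**Proof of Proposition 3.5.** Suppose that, for some $\epsilon>0$ and along a subsequence,
$$\mathbb P\Big(\inf_t\|u-t\|_{L^1(B)}>\epsilon\delta\Big)>4\epsilon .\tag{13}$$
Fix $\eta\in(0,\epsilon)$. Choose $\zeta\in C_c^\infty(R)$ with values in $[0,1]$, and put $\zeta'=\zeta\circ T^{-1}$, extended by zero. We require $\zeta=1$ on $B$. We also require $\zeta$ and $\zeta'$ to equal one on the two compact sets of Proposition 3.3.

Repeat the derivation of (1) with the weight $1-\zeta(x)$. Since $\zeta(x)=\zeta'(y)$ under $\pi$, we get
$$0\le\int(1-\zeta)D\,d\hat\pi+\int(1-\zeta)\hat D\,d\pi=\langle(1-\zeta)u,\hat f-f\rangle+\langle(1-\zeta')v,\hat g-g\rangle-I,$$
where
$$I=\int\big(\zeta(x)-\zeta'(y)\big)v(y)\,d\hat\pi .$$
The bias parts of the two brackets are $O_P(h^{s+1}\delta)=o_P(\delta^2)$. Proposition 3.3 therefore gives
$$I\le3\eta\delta^2\tag{14}$$
outside an event of probability at most $2\eta+o(1)$.

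Choose an open set $U$ with $\operatorname{supp}\zeta\subset U\Subset R$. By (11), w.h.p. only points $x\in U$ contribute to $I$. For such points, $\zeta'(\hat T(x))=\zeta(S(x))$ and
$$v(\hat T(x))=-u(x)+D(x,\hat T(x))=-u(x)+O(|\nabla u|^2).$$
Using (12) and Lemma 3.2, we find
$$I=-\int u\,a\nabla u\cdot\nabla\zeta+o_P(\delta^2).\tag{15}$$
For each test function $\chi$, Lemma 3.1 also gives
$$\langle\chi,\varrho\rangle=O_P(n^{-1/2}+h^{s+1})=o_P(\delta).$$

Pass to a subsequence along which the preceding $o_P$ statements hold almost surely, for a countable dense family of test functions. We may also assume that the w.h.p. statements hold eventually almost surely.

For a large constant $C'$, consider the event in (13), together with (14) and $\|u\|_{H^1(U)}\le C'\delta$. These hold simultaneously with probability at least $\epsilon/2$. Some outcome therefore satisfies all three infinitely often.

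For this outcome, a further subsequence of $u/\delta$ converges to some $u_\infty$, weakly in $H^1(U)$ and strongly in $L^2_{\rm loc}(U)$. By (2), $\operatorname{div}(a\nabla u_\infty)=0$. Test this equation with $\zeta u_\infty$ and use (14)–(15):
$$\int\zeta\,a\nabla u_\infty\cdot\nabla u_\infty=-\int u_\infty\,a\nabla u_\infty\cdot\nabla\zeta\le3\eta .$$
Poincaré's inequality gives $\epsilon\le\inf_t\|u_\infty-t\|_{L^1(B)}\le C_B\sqrt\eta$. The constant $C_B$ does not depend on $\eta$, so this is a contradiction for small $\eta$. ∎

### A.4 Proof of Theorem 4.1

Place $x_0$ at the origin, and choose a small ball $B$ centred there with $2B\Subset R$. Extend $a$ from $2B$ to a uniformly elliptic symmetric $C^\alpha$ matrix field on $\mathbb R^d$. Let $G$ be the fundamental solution of $-\operatorname{div}(a\nabla\cdot)$.

The Green function bound [12] and interior Schauder estimates give, locally,
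$$|G|\le C|x-z|^{2-d},\qquad |\nabla_xG|+|\nabla_zG|\le C|x-z|^{1-d},\qquad |\nabla_z\nabla_xG|\le C|x-z|^{-d}.$$
The $\alpha$-Hölder seminorm of $\nabla_z\nabla_xG(x,\cdot)$ on $B(z,|x-z|/2)$ is at most $C|x-z|^{-d-\alpha}$.

Take $\chi\in C_c^\infty(2B)$ equal to one on $B$, and define $w(x)=-\langle\chi G(x,\cdot),\varrho\rangle$. With $\varphi_x=\chi\nabla_xG(x,\cdot)$,
$$\nabla w(x)=\langle\varphi_x,\hat f-f\rangle-\langle\varphi_x\circ T^{-1},\hat g-g\rangle .\tag{16}$$

**Step 1: size of $w$.** Lemma 3.1(iii) bounds the centred part of (16) by $C_p\delta$ in every $L^p(\mathbb P)$.

For the bias, use the first bound in Lemma 3.1(ii). Near the pole take $p=0$, and elsewhere take the first-order Taylor polynomial. The bias is then at most
$$Ch^{s+1}+Ch^{s+1+\alpha}\int_{Ch\le|z|\le C}|z|^{-d-\alpha}\,dz\le Ch^{s+1}.$$
Composition with $T^{-1}$ preserves these estimates. Hence $\|\nabla w\|_{L^p(B)}=O_P(\delta)$ for every finite $p$.

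Similarly, $w(x)$ has bias $O(h^{s+1})$ and variance at most
$$\frac Cn\int_{|z|\le C}(h+|z|)^{4-2d}\,dz=o(\delta^2).$$
Therefore
$$\|w\|_{L^1(B)}=O_P(h^{s+1})+o_P(\delta).\tag{17}$$

**Step 2: reduction to $w$.** On $B$, equation (2) reads $\operatorname{div}(a\nabla(u-w))=\operatorname{div}q$. For concentric balls $B''\Subset B'\subset B$, the interior $W^{1,p}$ estimate gives
$$\|\nabla u\|_{L^p(B'')}\le O_P(\delta)+Cn^{-\gamma}\|\nabla u\|_{L^p(B')} .$$
Start from $\|\nabla u\|_\infty\le C$ and iterate $\lceil1/\gamma\rceil$ times. We obtain $\|\nabla u\|_{L^p(B_*)}=O_P(\delta)$, where $B_*=B/2$.

Let $\tilde w\in H_0^1(B_*)$ solve $\operatorname{div}(a\nabla\tilde w)=\operatorname{div}q$. Then $\|\nabla\tilde w\|_p=O_P(n^{-\gamma}\delta)$. The function $H=u-w-\tilde w$ solves the homogeneous equation in $B_*$.

W.h.p., the functions $u$, $w$ and $H$ are bounded in $C^{1,\alpha}$ near the origin; for $w$ this holds because $\varrho$ is bounded. The same is then true of $\tilde w$. Interpolation gives
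$$|\nabla\tilde w(0)|=O_P\big((n^{-\gamma}\delta)^{\alpha p/(\alpha p+d)}\big).$$
Since $\delta\ge n^{-1/2}$, this is $o_P(\delta)$ for $p$ large. The interior gradient estimate for $H$ now yields
$$|\nabla u(0)-\nabla w(0)|\le C\inf_t\|u-t\|_{L^1(B)}+C\|w\|_{L^1(B)}+o_P(\delta).\tag{18}$$
So far only (A1)–(A3) have been used. When $nh^{2s+d}\to0$, Proposition 3.5 and (17) show that the right side of (18) is $o_P(\delta)$.

**Step 3: the Gaussian limit.** The bias in (16) is $o(\delta)$. Its centred part is a sum of independent variables bounded by $Ch^{1-d}/n=o(\delta)$. Lindeberg's theorem applies once the covariance is identified.

Let $G_0$ be the fundamental solution for the constant matrix $a(0)$. By rescaling, Schauder compactness and uniqueness, $h^{d-1}\varphi_0(hz)\to-\nabla G_0(z)$ for $z\neq0$. Dominated convergence, with the majorant $(1+|z|)^{2-2d}$, shows that the first term of (16), divided by $\delta$, has limiting covariance
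$$f(x_0)\int(K*\nabla G_0)(K*\nabla G_0)^\top=\frac1{(2\pi)^df(x_0)}\int\frac{kk^\top|\widehat K(k)|^2}{(k^\top Ak)^2}\,dk .$$
For the second term, replace $\nabla G_0$ by $(\nabla G_0)\circ J^{-1}$ and $f(x_0)$ by $g(T(x_0))=f(x_0)/|\det J|$. A change of variables gives the same expression with $\widehat K(J^{-\top}k)$.

The two terms are independent. Finally,
$$\hat T(x_0)-T(x_0)=M^{-1}\nabla u(0)+O(|\nabla u(0)|^2),\tag{19}$$
which proves (3). The integral converges because $d\ge3$, and it is positive definite because $\widehat K(0)=1$. ∎

### A.5 Proof of the remaining results

**Proof of Corollary 4.2.** Lemmas 3.1 and 3.4 give consistency of $\hat f(x_0)$, $\hat T(x_0)$ and $\nabla\hat T(x_0)$. Hence $\hat\Sigma\to\Sigma$ in probability, after identifying tangent spaces by parallel transport. Slutsky's lemma concludes. ∎

**Proof of Theorem 4.3(i).** Here $\delta=h^{s+1}=\varepsilon_n$. For fixed $(f,g)$, the claim follows from Lemma 3.2 and (16)–(19).

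Along an admissible sequence, the densities converge in $C^\alpha$. The normalized potentials converge uniformly, by compactness and uniqueness. The first part of the proof of Lemma 3.4 then bounds them in $C^{2,\alpha}$ near $x_0$. Thus the maps $T_n$ are local diffeomorphisms with uniform $C^{1,\alpha}$ bounds, and their matrices $a$ are uniformly elliptic and Hölder.

The global bounds of Lemma 3.2 depend only on the geometry and the bounds on the densities. Lemma 3.4 and Steps 1–2 of Section A.4 depend, in addition, only on these local bounds. The estimate therefore holds along the sequence. ∎

**Proof of Theorem 4.3(ii).** Let $h=n^{-1/(2s+d)}$, and choose $\omega_1\in C_c^\infty(B_1)$ with $\nabla\omega_1(0)\neq0$. For a small fixed $t>0$, put
$$\phi_n=\phi+th^{s+2}\omega_1\big((x-x_0)/h\big).$$
Define $T_n$ on $B(x_0,h)$ by $\nabla_xc(x,T_n(x))=\nabla\phi_n(x)$, taking the solution near $T(x)$. Set $T_n=T$ elsewhere. Since $T_n-T\to0$ in $C^1$ near $x_0$, the map $T_n$ sends a small ball diffeomorphically onto its image under $T$. Hence it sends $f_n=(g\circ T_n)|\det\nabla T_n|$ to $g_n=g$.

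We check that $T_n$ is optimal. Choose a small ball $B$ around $x_0$ and a smaller neighbourhood $V$ of $T(x_0)$ such that $D(\cdot,y)$ is uniformly convex on $B$ for $y\in V$. We can arrange that, for large $n$, the gap is bounded below by a positive constant on
$$(\mathcal X\setminus B)\times V\qquad\text{and}\qquad B(x_0,h)\times(\mathcal Y\setminus V).$$
The perturbation tends to zero in $C^2$. If $T_n(x)\in V$, the critical point $x$ therefore minimizes $c(\cdot,T_n(x))-\phi_n$ globally. If $T_n(x)\notin V$, the minimizer is unchanged. Duality gives optimality.

The potentials $\phi_n$ are bounded in $C^{s+2}$ near $x_0$, so $f_n$ is bounded in $C^s$. The difference $f_n-f$ is supported in $B(x_0,h)$ and is at most $Ct^{\min(s,1)}h^s$. The sequence is thus admissible, and the Kullback–Leibler divergence between the two experiments is at most
$$Cnt^{2\min(s,1)}h^{2s+d}=Ct^{2\min(s,1)} .$$
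On the other hand, $\operatorname{dist}(T_n(x_0),T(x_0))\ge th^{s+1}/C$. For small $t$, Pinsker's inequality and Le Cam's two-point argument give the claim. ∎
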